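# Weyl groups of Cuntz–Krieger algebras and the algebraic K-theory of the sphere spectrum

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to Quillen's plus construction, the classifying spaces of the Weyl groups of all simple Cuntz–Krieger algebras and of the mapping class groups of all nontrivial irreducible shifts of finite type. The answer is given by Waldhausen's space $K(\mathbb S)=A(*)$. In particular, the Weyl group of $\mathcal O_2$, which is the automorphism group of Thompson's group $V$, has the homology of $\Omega_0K(\mathbb S)$. As an application we answer two questions of Boyle and Chuysurichay.

## 1. Introduction

Let $A$ be an irreducible square matrix of nonnegative integers that is not a permutation matrix. We study two groups.

- The *Weyl group* $\mathfrak W_A=\operatorname{Aut}(\mathcal O_A;D_A)/\operatorname{Aut}_{D_A}(\mathcal O_A)$ was introduced for $\mathcal O_n$ by Cuntz [C]. It is the automorphism group of the Deaconu–Renault groupoid $G_A$; see Komura [K].
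- The *mapping class group* $\mathfrak M_A$ consists of the isotopy classes of self flow equivalences of the two-sided shift defined by $A$.

For $A=(2)$ these are $\operatorname{Aut}(V)$ and $\operatorname{Out}(V)$, by [Ma] and Proposition 3.3 below.

### Previous results

Conti, Hong and Szymański [CHS] and Komura [K] described restricted Weyl groups dynamically. Bleak, Cameron, Maissel, Navas and Olukoya [BCMNO] described the automorphisms of Higman–Thompson groups by transducers. The outer automorphism groups have undecidable order problem [BBCO] and are C\*-simple [X]. Their identification with mapping class groups of full shifts was announced in [O].

Franks [F] classified the shifts up to flow equivalence. Boyle [B] proved that the Bowen–Franks representation $\mathfrak M_A\to\operatorname{Aut}(\operatorname{coker}(1-A))$ is onto. Boyle and Chuysurichay [BC, §3] asked whether its kernel is simple, and whether it is perfect.

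The homology of the inner part of $\mathfrak W_A$, the topological full group, was determined by Szymik and Wahl [SW] and Li [L]. To my knowledge, no homology group of positive degree was known for $\mathfrak W_A$ or $\mathfrak M_A$, not even the abelianization of $\operatorname{Out}(V)$.

### New results

Let $\mathcal E$ be the ∞-category of finite spectra with cells in dimensions $0$ and $1$. Let $\chi:\mathcal E^{\simeq}\to K(\mathbb S)$ be the canonical map from its space of objects to the K-theory space. Let $C_A\in\mathcal E$ be the cofibre of $1-A$ acting on a wedge of sphere spectra, and let $u_A:\mathbb S\to C_A$ be the sum of the $0$-cells.

A map is *acyclic* if all its homotopy fibres have the homology of a point. Such a map is bijective on components. It is a homology isomorphism for all local coefficients on the target, and on fundamental groups it is onto with perfect kernel.

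**Theorem A.** *There is an acyclic map*
$$\coprod_{[A]}B\mathfrak M_A\longrightarrow\operatorname{fib}\big(\chi:\mathcal E^{\simeq}\to K(\mathbb S)\big),$$
*where $[A]$ runs over flow equivalence classes and the fibre is taken over zero. In particular, $B\mathfrak M_A$ maps acyclically to a component of*
$$\operatorname{fib}\big(B\operatorname{Aut}(C_A)\to K(\mathbb S)\big).$$
*Likewise, $B\mathfrak W_A$ maps acyclically to a component of*
$$\operatorname{fib}\big(B\operatorname{Aut}(C_A,u_A)\to K(\mathbb S)\big).$$

Here $\operatorname{Aut}$ denotes the space of self-equivalences, taken under $\mathbb S$ in the last case. Theorem A extends the theorems of Franks and Boyle, which concern $\pi_0$ and a quotient of $\pi_1$, to all degrees.

**Corollary B.** *Both $B\operatorname{Aut}(V)^+$ and $B\operatorname{Out}(V)^+$ are equivalent to $\Omega_0K(\mathbb S)$. Each of these two groups has abelianization $\mathbb Z/2$. Its commutator subgroup is perfect, with Schur multiplier $\mathbb Z/24\oplus\mathbb Z/2$.*

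**Corollary C.**

1. *Let $\det(1-A)\ne0$, and let $G$ be $\mathfrak W_A$ or $\mathfrak M_A$. Then every $H_i(G;\mathbb Z)$ is finitely generated, and*
$$H^*(G;\mathbb Q)\cong\mathbb Q[x_4,x_8,x_{12},\dots],\qquad |x_i|=i.$$
2. *The Weyl group of $\mathcal O_n$ has abelianization $\mathbb Z/2$ for even $n$ and $(\mathbb Z/2)^2$ for odd $n$. Its commutator subgroup is perfect.*
3. *The kernel of the Bowen–Franks representation is never simple. If $\det(1-A)\neq0$, it is not perfect.*

### Method

We identify $B\mathfrak M_A$ with a moduli space of directed graphs (§3). This is an analogue for flows of Wagoner's theorem on the space of Markov partitions [Wag]. We then show that the homology of the space of graphs with a given spectrum does not change when vertices are added (§§4–5). Finally, we compute the spaces obtained by allowing vertices to be added, for graphs (§6) and for spectra (§7). The last step borrows ideas from Waldhausen's and Igusa's expansion spaces [I] and from Suslin's work on Volodin K-theory [Su].

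Fibres and colimits are homotopical, "monoid" means $E_\infty$-monoid in spaces, and $|\mathcal C|$ is the classifying space of a category. Besides standard homotopy theory, we use the following results.

**(Q1)** If every point of a monoid $M$ is a summand of $y$, the telescope of adding $y$ maps acyclically to the group completion of $M$ [RW].

**(Q2)** Let the cofibrations of $\mathcal E$ be the maps with cofibre in $\mathcal E$. Then $\Omega|S_\bullet\mathcal E|\simeq K(\mathbb S)$. This is the resolution theorem [Sa, §1] applied to the free modules, together with [Wal].

**(Q3)** Up to isotopy, every flow equivalence of shifts of finite type is induced by a conjugacy between return maps to clopen cross sections [PS; BCE, Theorem 4.1]. Every conjugacy is a composite of elementary strong shift equivalences and their inverses [Wi].

**(Q4)** The groups $\pi_iK(\mathbb S)$ are finitely generated. For $i>0$ they have rank one if $i=5,9,13,\dots$ and rank zero otherwise. For $i=1,2,3$ they are $\mathbb Z/2$, $\mathbb Z/2$ and $\mathbb Z/24\oplus\mathbb Z/2$. The map to $K_i(\mathbb Z)$ is an isomorphism for $i\le2$. See [R, BM] and the references there to Borel, Dwyer and Waldhausen.

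## 2. Graphs and their monoids

A *graph with boundary $(I,O)$* is a finite directed multigraph $E$ with vertex set $I\sqcup E^\circ\sqcup O$. No edge enters an *input* $i\in I$, and no edge leaves an *output* $o\in O$. The vertices in $E^\circ$ are *interior*. The graph is

- *closed* if $I=O=\varnothing$;
- *irreducible* if exactly one strongly connected component, the *core*, contains a cycle, and the core is not a single cycle;
- *full* if it is irreducible, every input reaches the core, and the core reaches every output.

Suppose $U\subset E^\circ$ spans no directed cycle. The *elimination* $E/U$ has the vertices outside $U$. Its edges are the nontrivial paths between these vertices whose intermediate vertices all lie in $U$. The graph $E/U$ is irreducible, or full, exactly when $E$ is.

Let $M(E)$ be the monoid presented by generators $E^\circ\sqcup O$ and one path
$$v\simeq\sum_{e:v\to w}w$$
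for each $v\in E^\circ$. It has marked points $a_i=\sum_{e:i\to w}w$ for $i\in I$ and $b_o=o$ for $o\in O$. Elimination does not change the triple $(M(E),a,b)$, since it removes generators together with relations expressing them in terms of the others.

The group completion $N(E)\in\mathcal E$ has a $0$-cell for each generator and a $1$-cell for each relation. For the graph of $A$ it is $C_A$.

A *future* of a vertex $v$ is a path from $v$ that is infinite or ends at an output. The futures form a compact space $X_v$, with cylinder sets $[q]$. *Pasts* are defined symmetrically, and a *complete path* is a past followed by a future. A *prefix replacement* is a map $[q]\to[q']$, $qy\mapsto q'y$.

Call a future *generic* if it is finite or not eventually periodic. In an irreducible graph the generic futures are dense, and a prefix replacement fixing one of them has $q=q'$.

**Lemma 2.1.** *For irreducible $E$, the monoid $M(E)$ is the following groupoid under disjoint union. An object is a finite family $x=(v_j)$ in $E^\circ\sqcup O$, with space $|x|=\coprod X_{v_j}$. A morphism is a homeomorphism $|x|\to|x'|$ that is locally a prefix replacement.*

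*Proof.* Take the free coloured operad with one operation for each defining relation. Its symmetric monoidal envelope is the category of forests. The objects are the families $x$, and the morphisms come from reindexing and from expanding a vertex into the targets of its outgoing edges. By the universal property of the envelope, its classifying space is $M(E)$.

Expansions are cancellable under precomposition, and any two expansions of a family have a common expansion. So there is a calculus of fractions, and the classifying space is the groupoid of pairs of forests with matched leaves, modulo common expansion.

Such pairs give exactly the stated homeomorphisms. Suppose two pairs give the same homeomorphism. Expand until their domain forests agree and every leaf has a future. Evaluating at a generic future of each leaf shows that the pairs agree. ∎

The summands of $x$ therefore form the Boolean algebra of clopen subsets of $|x|$. By Stone duality, an equivalence $\Phi:M(E)\to M(E_0)$ gives natural homeomorphisms $|x|\cong|\Phi x|$. Thus each $X_v$ has a finite atlas of *charts*, which embed clopen pieces of $X_v$ as clopen sets of futures of $E_0$. They satisfy:

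**(C1)** A homeomorphism between clopen sets of futures of $E$ is locally a prefix replacement if and only if it is so in the charts.

**(C2)** Every future of $E_0$ has a neighbourhood that some prefix replacement carries into the image of a chart.

The atlas determines $\Phi$. A monoidal natural automorphism of $\Phi$ preserves all summands, so it is trivial. Hence the space
$$\mathcal S(I,O)=\{\text{triples }(M,a,b)\text{ arising from irreducible graphs}\}$$
is an ordinary groupoid.

Call an object $x$ *large* if $|x|$ is infinite. For closed graphs the next lemma is contained in [SW, L].

**Lemma 2.2.** *If $E$ is full, the map $M(E)^{\mathrm{large}}\to\Omega^\infty N(E)$ is acyclic.*

*Proof.* Every object expands into a sum of core vertices and outputs. A large object contains arbitrarily many disjoint copies of each of these. So every object embeds in every large object, with large complement. It follows that the isomorphism classes of large objects form a group, which is $\pi_0N(E)$.

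Apply (Q1) to a large object $y$. Since $x+ny$ embeds in $x$, the map $\operatorname{Aut}(x)\to\pi_1N(E)$ is onto for every large $x$. Let $G_x$ be its kernel.

Any two embeddings $x'\to x$ of large objects with large complements have isomorphic complements, so they differ by an element of $\operatorname{Aut}(x)$. After correcting this element on the complement, we may take it in $G_x$. We obtain canonical maps
$$j_{x',x}:H_*(G_{x'})\to H_*(G_x),$$
compatible with composition. In particular $j_{x,x}$ is idempotent.

The group $G_x$ acts on the points of $|x|$ that are tail equivalent to a fixed generic infinite future. By the preceding paragraph it is transitive on injective tuples of each length. The stabilizer of a tuple is the increasing union of the groups $G_{x'}$, where $x'$ is the complement of a small neighbourhood of the tuple. The image of $j_{x',x}$ is that of $j_{x,x}$, and its kernel dies at the next stage of the union. So the homology of each stabilizer maps isomorphically onto $\operatorname{im}j_{x,x}$.

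The semisimplicial set of injective tuples in an infinite set is contractible. In its equivariant spectral sequence all face maps are the identity of $\operatorname{im}j_{x,x}$. Hence $j_{x,x}$ is onto, so it is the identity, and all the maps $j$ are isomorphisms. By (Q1), $BG_x$ maps by a homology isomorphism to the universal cover of the corresponding component of $\Omega^\infty N(E)$. ∎

## 3. The space of presentations

Let $\mathcal G(I,O)$ be the category of irreducible graphs with boundary $(I,O)$. A morphism $E\to E'$ is an elimination $E/U$ together with an isomorphism $E/U\cong E'$ fixing the boundary.

**Theorem 3.1.** *The map $|\mathcal G(I,O)|\to\mathcal S(I,O)$ is an equivalence.*

### Sections

A *word* is a path through interior vertices, possibly of length zero. A word $w$ lies *strictly inside* $w'$ if $w'=pwq$ with $p$ and $q$ both nontrivial. A *section* of $E$ is a finite set $\mathcal W$ of words, none strictly inside another, such that every sufficiently long path contains one of them.

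Along any path, the occurrences of words of $\mathcal W$ are linearly ordered, with both endpoints moving weakly forward. Regard the inputs and outputs as additional words of length zero. Define a graph $E^{\mathcal W}$ with interior vertex set $\mathcal W$ as follows. An edge $w\to w'$ is a path that begins with $w$ and ends with $w'$, these two occurrences being consecutive.

The futures of $w$ in $E^{\mathcal W}$ form the cylinder $[w]$. Passing to a smaller section is an elimination. A section of $E/U$ is also a section of $E$, with the same associated graph.

**Lemma 3.2.** *Let $L$ be a finite set of words closed under subwords. Let $Z$ be a finite set of words disjoint from $L$, such that every word strictly inside a word of $Z$ belongs to $L$. Then the poset of sections containing $Z$ and disjoint from $L$ is contractible.*

*Proof.* Let $B$ be the set of minimal words outside $L$. Then $Z\cup B$ is a section. It suffices to contract the subposet of sections whose words have length at most a given large bound. We remove the words outside $Z\cup B$ one at a time, in order of decreasing length.

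Let $w$ be the next word. Deleting its first or its last edge gives a word $w'\notin L$. If a remaining section contains $w$, we may add $w'$ to it. Indeed, $w'$ is not strictly inside a word of $Z\cup B$, and the other remaining words are too short to contain it strictly. Also, a word strictly inside $w'$ is strictly inside $w$.

Adding $w'$ to every section that contains $w$, and then removing $w$, is a deformation of the poset. At the end, $Z\cup B$ is a greatest element. ∎

In particular, every section is connected to $E^\circ$. So the natural map $M(E^{\mathcal W})\to M(E)$, $w\mapsto[w]$, is an equivalence.

### Proof of Theorem 3.1

The fibre over a graph $E_0$ is the classifying space of the category of pairs $(E,\Phi)$, where $\Phi:M(E)\to M(E_0)$ is an equivalence preserving the marked points. We deform an arbitrary diagram $(E_k,\Phi_k)$, indexed by a finite poset $P$, to a constant diagram.

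Eliminating all interior vertices that lie on no complete path is natural. We may therefore assume that there are none.

We use the following principle. Suppose each $k\in P$ is functorially assigned a contractible poset. Then the Grothendieck construction maps to $P$ by a homotopy equivalence, and any two sections of this map are homotopic.

**Step 1: long words.** By Lemma 3.2, the poset of all sections of $E_k$ is contractible. So is the poset of sections whose words all have length at least $\ell$. Both are functorial in $k$. Hence, after changing $P$, we may replace our diagram by a finite diagram of graphs $E_k^{\mathcal W}$ whose words have length at least $\ell$. Here $\ell$ is as large as we wish relative to the original diagram.

**Step 2: labels.** Choose atlases for the original $\Phi_k$. At an input use the given identification of future spaces. Take $\ell$ so large that, on cylinders of length at least $\ell$:

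- each cylinder lies in a chart;
- prepending an edge is, in the charts, a single prefix replacement;
- charts from comparable members of $P$ differ by a single prefix replacement.

For a word $w$ of length at least $\ell$, restrict a chart to $[w]$ and delete the longest common prefix of its image. This is the removal of incomplete response from transducer theory; compare [BCMNO]. We get a chart $c_w$ with values in the futures of some vertex $\varphi(w)$ of $E_0$. Its image has no common first edge.

Let $p$ be a path beginning with $w$ and ending with $w'$. The induced inclusion $[w']\to[w]$ is a single prefix replacement in these charts. Since the image of $c_{w'}$ has no common first edge, it has the form $y\mapsto\varphi(p)y$. The same holds when $p$ starts at an input or ends at an output.

Thus $\varphi$ is a functor from the path category of $E_k^{\mathcal W}$ to that of $E_0$, fixing the boundary. We call $\varphi(p)$ the *label* of $p$. The third condition on $\ell$ makes the labels compatible with the diagram. No cycle has trivial label, because the charts are injective. Therefore $c_w$ sends each future to its label.

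We now have a finite diagram of compatibly labelled graphs $E$, in which each $\Phi$ is given by taking labels.

**Step 3: every complete path of $E_0$ has exactly one lift to $E$.** Here a lift comes with an alignment of its label with the given path. For paths starting at an input the claim holds because $\Phi$ preserves the marked points. So consider a left-infinite path.

By (C2) and compactness, every future in $E_0$ becomes a label after a prefix of bounded length is deleted. Lifting longer and longer tails and passing to a limit gives existence.

For uniqueness, suppose two futures have labels $qz$ and $q'z$, where $q$ and $q'$ are no longer than the longest label of an edge. By (C1) the two futures merge at some position of $z$. Since the charts are injective, merging by a given time is an open condition on such pairs. By compactness the merging time is bounded. Applying this arbitrarily far to the left gives uniqueness.

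By compactness again, the list of vertices that the lift visits at a given position depends only on a window of bounded size around that position.

**Step 4: growing windows.** Pad labels with blank letters beyond the inputs and outputs. An *$(m,n)$-state* at $v\in E^\circ$ is a triple $(v,\alpha,\beta)$. Here $\alpha$ consists of the last $m$ letters of the label of some past of $v$, and $\beta$ of the first $n$ letters of the label of some future of $v$.

Fix $m$ and $n$. Choose nonempty sets $S_v\subset\{n,n+1\}$ such that $\max S_v\le\min S_{v'}$ whenever a nontrivial path from $v$ to $v'$ has trivial label. Each visit of a complete path to $v$ determines an $(m,j)$-state for each $j\in S_v$. List these states by time of visit, and then by $j$.

Both ends of the windows move weakly forward along this list. So a state and the future determine all later states, while a state and the past determine all earlier ones. Form the graph whose interior vertices are the states, and whose edges are the possible successions, recording the edge of $E$ traversed, if any. It has the same complete paths as $E$ and inherits labels. Shrinking the sets $S_v$, or eliminating vertices of $E$, induces an elimination of this graph.

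The choices $(S_v)$ form the face poset of a subcomplex of the cube $[n,n+1]^{E^\circ}$. This subcomplex is contractible: lower the coordinates one at a time, in an order compatible with the paths of trivial label.

Let $E^{m,n}$ be the graph of $(m,n)$-states. The principle above shows that the diagrams $E^{m,n}$ and $E^{m,n+1}$ are homotopic. By symmetry we may also increase $m$. So our diagram $E=E^{0,0}$ is homotopic to $E^{n,n}$ for every $n$.

**Step 5: contraction.** Let $\widehat E$ be the graph whose interior vertices are all padded windows of radius $n$ centred at vertices of complete paths of $E_0$. Its edges are their successions, including those from the inputs and to the outputs.

For large $n$, Step 3 shows that $E^{n,n}$ is obtained from $\widehat E$ by replacing each interior vertex with a finite chain of copies joined by single edges. An empty chain means that the vertex is eliminated. The morphisms of the diagram preserve the order in these chains.

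Append a new copy to every chain, and then eliminate all the old copies. This is a natural zigzag, compatible with labels, to the constant diagram $\widehat E$. ∎

### The two groups

**Proposition 3.3.** *We have $\mathcal S(\varnothing,\varnothing)\simeq\coprod_{[A]}B\mathfrak M_A$. If $E$ is the graph of $A$ and $u=\sum_v v$, then $\operatorname{Aut}(M(E),u)\cong\mathfrak W_A$.*

*Proof.* By §2, the automorphisms of $(M(E),u)$ are the homeomorphisms of the one-sided shift $|u|$ that normalize the pseudogroup of local prefix replacements. These are the automorphisms of its groupoid of germs $G_A$, which form $\mathfrak W_A$ by [K].

An elimination of closed graphs passes to the return map of a cross section, so it gives an isotopy class of flow equivalences. By Theorem 3.1 we obtain a functor from $\mathcal S(\varnothing,\varnothing)$ to the groupoid of flows.

This functor is full by (Q3). Indeed, an elementary strong shift equivalence consists of the two eliminations of a bipartite graph, and a clopen cross section is a set of vertices of a higher block graph.

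For faithfulness, suppose $\Phi\in\operatorname{Aut}(M(E))$ gives an isotopically trivial flow equivalence. Represent $\Phi$ by labels on a higher block graph, as in Step 2. Steps 4 and 5 respect labels, so the flow equivalence is the one given by taking labels. An isotopy to the identity moves the standard cross section through a continuous, hence locally constant, integer time. So taking labels is locally a power of the shift. Fixing a past, we see that every chart is locally a prefix replacement. Hence $\Phi$ is trivial. ∎

## 4. Forgetting the boundary

Let $\mathcal T(I,O)\subset\mathcal S(I,O)$ consist of the components coming from full graphs. Let $\mathcal K(I,O)$ be the space of triples $(N,a,b)$ with
$$N\in\mathcal E,\qquad a:\mathbb S[I]\to N,\qquad b:\mathbb S[O]\to N.$$
Group completion gives a map $\mathcal T(I,O)\to\mathcal K(I,O)$. Write $F(\kappa)$ for its fibre over $\kappa$.

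**Lemma 4.1.** *Deleting the boundary gives an acyclic map $F(N,a,b)\to F(N/b)$.*

*Proof.* The fibres of $\mathcal T(I,O)\to\mathcal T(\varnothing,O)$ are $(M^{\mathrm{large}})^I$. Those of the corresponding map for $\mathcal K$ are $(\Omega^\infty N)^I$. By Lemma 2.2 we may therefore assume $I=\varnothing$.

Fix a closed irreducible graph $E$, with transpose $E^t$. Apply Theorem 3.1, transpose all graphs, and apply Theorem 3.1 again. This identifies the fibre of $\mathcal S(\varnothing,O)\to\mathcal S(\varnothing,\varnothing)$ over $E$ with $M(E^t)^O$. Full graphs correspond to tuples of large objects. The corresponding fibre for $\mathcal K$ is the space of extensions $\operatorname{Map}(N(E),\Sigma\mathbb S[O])$.

These constructions commute with merging and deleting outputs. After transposition, merging is addition of inputs. Letting $O$ vary therefore gives a map of Segal Γ-spaces, and hence a map of connective spectra
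$$\theta:N(E^t)\to\Sigma DN(E),$$
where $D$ is Spanier–Whitehead duality. By Lemma 2.2 it suffices to show that $\theta$ is an equivalence. We check this on cellular chains.

The generator $v$ of $M(E^t)$ corresponds to $E$ with one extra edge from $v$ to an output $o$. This adds $o$ to the relation at $v$. So $\theta$ sends the $0$-cell $v$ to the dual of the $1$-cell $v$, up to sign.

The relation of $M(E^t)$ at $v$ corresponds to the following zigzag. Give the old outgoing edges of $v$ to a new vertex $v'$, and let $v$ have just two outgoing edges, to $v'$ and to $o$. Eliminating $v'$ gives the graph of the preceding paragraph. Eliminating $v$ gives $E$ with an extra edge $w\to o$ for each edge $w\to v$. On presentations this is the change of generator $v=v'+o$. So $\theta$ sends the $1$-cell $v$ to the dual of the $0$-cell $v$, up to sign. ∎

## 5. Adding vertices

Let $\mathcal Q$ be the category of finite sets in which a morphism $s\to s'$ is an injection $s'\to s$ together with a colouring of its complement by $0$ and $1$. Put
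$$J=|\mathcal Q|,\qquad\mathcal T(s)=\mathcal T(s,s),\qquad\mathcal K(s)=\mathcal K(s,s).$$

Then $\mathcal T\to\mathcal K$ is a map of functors on $\mathcal Q$. For an element $i$ of colour $0$ we impose $b_i=0$, and for an element of colour $1$ we impose $b_i=a_i$. We then forget $a_i$ and $b_i$. These operations compose coherently, since they are pushouts along maps of free objects induced by maps of pointed sets.

Denote the two operations by $\partial^0_i$ and $\partial_i^1$. Write $\partial^0$ and $\partial^1$ when they are applied to all of $s$.

Geometrically, $s$ is a set of *marked* vertices of a closed graph, each cut into an input and an output. The operation $\partial_i^0$ deletes the vertex $i$, and $\partial_i^1$ unmarks it. Both preserve fullness.

**Theorem 5.1.** *Every map $F(\kappa)\to F(\partial_i^\epsilon\kappa)$ is a homology isomorphism. It remains so after passing to the maximal abelian cover of each component.*

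We first show that every compact family of graphs can be marked. Let $\mathcal Q^+\subset\mathcal Q$ consist of the nonempty sets and the morphisms using only colour $1$.

**Lemma 5.2.** *Every map from a finite complex to $\mathcal T(\varnothing)$ lifts up to homotopy through $\partial^1:\operatorname{colim}_{\mathcal Q^+}\mathcal T\to\mathcal T(\varnothing)$.*

*Proof.* By Theorem 3.1 it suffices to treat a diagram of strongly connected graphs $E_k$ indexed by a finite poset $P$. Order $P$ so that $E_k$ is an elimination of $E_l$ when $k\le l$.

Inductively choose a primitive closed path $\gamma_k$ in each $E_k$, so that $\gamma_k$ and $\gamma_l$ give different periodic orbits of $E_l$ whenever $k<l$. For a nonempty chain $c\subset P_{\le l}$ put
$$Z_c=\{\gamma_k^{\,\ell}:k\in c\},$$
a set of words in $E_l$. For large $\ell$, no word of $Z_c$ occurs in another.

*Claim.* For large $\ell$ and every section $\mathcal W\supset Z_c$, cutting $E_l^{\mathcal W}$ at $Z_c$ gives a full graph.

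Choose two more periodic orbits $\delta,\delta'$ of $E_l$. Let $r$ exceed the diameter of $E_l$, the periods of all these orbits, and the length of every path common to two of them. Take $\ell\ge4r$. A *run* is a subpath of $\gamma_k^\infty$ for some $k\in c$. A position in a path is *safe* if the preceding $2r$ edges do not form a run.

From a safe position we can reach $\delta$ in fewer than $r$ steps and stay there. Every run using a new edge has length less than $4r$, so this creates no occurrence of a word of $Z_c$.

The position just after a run of length at least $2r$ has been broken is safe. Hence every periodic path avoiding $Z_c$ has a safe position. Also, $\gamma_k^{\,\ell}$ can be continued to a safe position without a new occurrence, by leaving $\gamma_k$ within one period.

The same statements hold backwards. So in the cut graph every cycle lies in the component of $\delta$, which also contains $\delta'$. Every input reaches this component, and it reaches every output. This proves the claim.

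Now consider the poset of triples $(l,c,\mathcal W)$ as above, ordered componentwise. For fixed $l$ and $c$, the choices of $\mathcal W$ form a contractible poset by Lemma 3.2. For fixed $l$, the chains $c$ form a contractible poset. So the projection to $P$ is an equivalence. The cut graphs $(E_l^{\mathcal W},Z_c)$ give the required lift. ∎

### Proof of Theorem 5.1

We first use ordinary homology and argue by induction on the degree $d$. For $\kappa\in\mathcal K(s)$, Lemma 4.1 defines a map
$$t_\kappa:\ H_dF(\partial^0\kappa)\ \xleftarrow{\ \cong\ }\ H_dF(\kappa)\longrightarrow H_dF(\partial^1\kappa).$$
It is the composite of the maps that add the vertices of $s$ one at a time. By two-out-of-three it suffices to show that $t_\kappa$ is invertible when $|s|=1$.

**Splitting relations.** Consider data $\lambda=(N;a_1,a_2;b)$ with two inputs and one output. We can add the inputs, obtaining $\lambda'=(N;a_1+a_2;b)$. Or we can adjoin generators with $b=b_1+b_2$, obtaining data $\lambda''$ with two inputs and two outputs.

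Both operations are defined on monoids and preserve fullness. They give naturally equivalent results after $\partial^0$, and also after $\partial^1$. Since $F(\lambda)\to F(N/b)$ is a homology isomorphism, $t_{\lambda'}=t_{\lambda''}$. Adding the two vertices of $\lambda''$ in turn gives
$$t_{(N;a_1+a_2;b)}=t_{\kappa'}\circ t_{(N;a_1;b)},\tag{1}$$
where $\kappa'=\partial_1^1\lambda''$ has the image of $a_2$ as its input.

For $C\in\mathcal E$ and $y\in[C,\Sigma\mathbb S]$, let $\mathbb S\xrightarrow{b}N_y\to C$ be the corresponding extension. Put
$$\tau_y=t_{(N_y;0;b)}:H_dF(C)\to H_dF(C),\qquad\sigma=\tau_0 .$$
Now take data $(N;0;b_1,b_2)$ with extension class $(y,y')$. We can identify the two outputs, or we can duplicate the input. The same argument as before gives
$$\tau_{y+y'}=\tau_{y'}\tau_y.\tag{2}$$
In particular $\sigma^2=\sigma$ and $\sigma\tau_y=\tau_y$. Taking $a_2=0$ in (1), we conclude that
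$$\operatorname{im}t_\kappa\subset\operatorname{im}\sigma\qquad\text{whenever }s\neq\varnothing.\tag{3}$$

**The map $\sigma$ is onto.** Fix $C$. Let $\mathcal B$ be the ∞-category of triples consisting of $s\in\mathcal Q^+$, $\kappa\in\mathcal K(s)$, and an equivalence $\partial^1\kappa\simeq C$. Let $\iota=(\mathbb S;0;1)$ be the data of an isolated marked vertex. The natural zigzag
$$\kappa\longleftarrow\kappa\oplus\iota\longrightarrow C\oplus\iota$$
shows that $|\mathcal B|$ is contractible.

The map $\operatorname{colim}_{\mathcal B}F(\kappa)\to F(C)$ is a base change of the map in Lemma 5.2. It is therefore onto on homology. Consider the spectral sequence
$$H_p(\mathcal B;H_qF)\Longrightarrow H_{p+q}\big(\operatorname{colim}_{\mathcal B}F\big).$$
By induction the coefficient system is locally constant for $q<d$. So the terms with $p>0$ and $q<d$ vanish. Hence $H_dF(C)$ is generated by the images of the maps $t_\kappa$, and (3) shows that $\sigma$ is onto.

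**Conclusion.** A surjective idempotent is the identity. By (2), every $\tau_y$ is therefore invertible. Taking $a_2=-a_1$ in (1) shows that every one-vertex map $t_\kappa$ has a one-vertex map $t_{\kappa'}$ with $t_{\kappa'}t_\kappa$ invertible. Thus all these maps are injective. As $t_{\kappa'}$ is also onto, it is invertible, and so is $t_\kappa$.

Now repeat the argument with every component of every $F(\kappa)$ replaced by its maximal abelian cover. By what we have proved, all the maps between these fibres used above are bijective on $\pi_0$ and $H_1$. So they lift, uniquely up to deck transformations. Lemma 4.1 applies to the covers because its maps are acyclic. In the spectral sequence use the cover pulled back from $F(C)$. Relations (1) and (2) hold up to deck transformations, which affects none of the conclusions about images or invertibility. ∎

## 6. The colimit for graphs

**Theorem 6.1.** *The projection $\operatorname{colim}_{\mathcal Q}\mathcal T\to J$ is an equivalence.*

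Let $\mathcal D$ be the category of closed graphs without directed cycles. A morphism deletes some vertices, eliminates some others, and identifies the result with the target. Colouring deleted vertices $0$ and eliminated vertices $1$ gives a functor $\mathcal D\to\mathcal Q$.

**Lemma 6.2.** *The map $|\mathcal D|\to J$ is an equivalence.*

*Proof.* Let $\mathcal D_n$ be the same category, with each graph carrying a level function to $\{1,\dots,n\}$ that weakly increases along edges. These form a simplicial category. The inner faces merge adjacent levels, and the outer faces delete the bottom or top level.

For $n\geq2$ we claim that splitting off the top level gives an equivalence
$$|\mathcal D_n|\to|\mathcal D_{n-1}|\times|\mathcal D|.$$
Both categories are opfibred over $\mathcal D$, so we may fix the top level. We must then show that forgetting the edges into it is an equivalence. For each top vertex $o$, insert a new vertex $o'$ at level $n-1$. Let $o'$ receive all edges from lower levels that went to $o$, and give it one edge to $o$. Eliminating the new vertices restores the graph. Deleting them removes all edges into the top level. This natural zigzag proves the claim.

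Since $|\mathcal D|$ is connected, Segal's theorem gives $|\mathcal D|\simeq\Omega\|\mathcal D_\bullet\|$, and the realization $\|\mathcal D_\bullet\|$ is simply connected. The same holds for the subcategory of edgeless graphs, which is $\mathcal Q$. It suffices to show that the inclusion of edgeless graphs is a homology isomorphism on these realizations.

Filter by the number $k$ of vertices. The noninvertible morphisms out of a graph with $k$ vertices are indexed by the proper faces of a $k$-cube. So the $k$-th filtration quotient is
$$\bigvee_{[E]}\big(S^k\wedge T_E\big)_{h\operatorname{Aut}(E)}.$$
Here $E$ runs over the acyclic graphs with $k$ vertices, and $T_E\subset(S^1)^{\wedge k}$ is the pointed simplicial set of level functions. Its realization is the one-point compactification of
$$\{x\in\mathbb R^k: x_v\le x_w\text{ for every edge }v\to w\}.$$
If $E$ has an edge, this is a proper closed convex cone with nonempty interior. It is homeomorphic to a closed half-space, so $T_E$ is contractible. Only the edgeless graphs contribute. ∎

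*Proof of Theorem 6.1.* Define a category $\mathcal H$ as follows. An object is a closed graph whose vertices are partitioned into *marked*, *plain* and *pending* vertices. We require that the pending vertices span no cycle, and that cutting at the marked vertices gives a full graph. A morphism may delete marked vertices or make them plain. It may also eliminate pending vertices or make them plain. It then identifies the result with the target.

Taking marked vertices is an opfibration $\mathcal H\to\mathcal Q$. An object of the fibre over $s$ is an elimination $E\to E/U$ of full graphs with boundary $(s,s)$, where $U$ is the pending set. So this fibre is the twisted arrow category of the category of these graphs. By Theorem 3.1,
$$|\mathcal H|\simeq\operatorname{colim}_{\mathcal Q}\mathcal T\quad\text{over }J.$$

Taking the subgraph spanned by the pending vertices is an opfibration $\mathcal H\to\mathcal D$. We contract its fibre over a graph $D$. Adjoin to an object $E$ a vertex $*$ with two loops and with one edge to and from every other vertex. Consider four objects:

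- $E_1$, in which $*$ is marked;
- $E_2$, in which $*$ is plain;
- $E_3$, obtained from $E_2$ by marking all the old plain vertices;
- $E_4$, the subgraph of $E_2$ spanned by $D$ and $*$.

All four belong to $\mathcal H$. There is a natural zigzag
$$E\leftarrow E_1\to E_2\leftarrow E_3\to E_4,$$
and $E_4$ does not depend on $E$. Hence $|\mathcal H|\simeq|\mathcal D|$. By Lemma 6.2, the functor $\mathcal H\to\mathcal Q$ taking pending vertices is an equivalence on classifying spaces.

Finally, this functor is homotopic to the one taking marked vertices. Consider the functor taking all vertices, with deleted vertices coloured $0$ and eliminated vertices coloured $1$. It maps naturally to the marked set by colouring the complement $1$. It maps naturally to the pending set by colouring the complement $0$. ∎

## 7. The colimit for spectra

Write $\overline{\mathcal K}=\operatorname{colim}_{\mathcal Q}\mathcal K$.

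**Theorem 7.1.** *The fibre of $\overline{\mathcal K}\to J$ over the empty set is $K(\mathbb S)$. The map to this fibre from $\mathcal K(\varnothing)=\mathcal E^{\simeq}$ is $\chi$.*

*Proof.* We begin with two observations.

*(a) Adding a fixed $Y\in\mathcal E$ is a self-equivalence of $\overline{\mathcal K}$.* Direct sum makes $\overline{\mathcal K}$ a monoid. Since $N/b$ and $N/(b-a)$ lie in the same component, attaching maps can be changed arbitrarily within a component. So every component contains a wedge of copies of $\mathbb S$ and $\Sigma\mathbb S$. Moreover $\mathbb S\oplus\Sigma\mathbb S$ lies in the component of zero. Thus $\pi_0\overline{\mathcal K}$ is a group.

*(b) For $Y\in\mathcal E$, define $\overline{\mathcal K}{}^{\,Y}$ like $\overline{\mathcal K}$, with the additional datum of a map $\Sigma^{-1}Y\to N$. Then forgetting this map is an equivalence $\overline{\mathcal K}{}^{\,Y}\to\overline{\mathcal K}$.*

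First suppose that $\Sigma^{-1}Y=\mathbb S[r]$ is free, and let $c:\mathbb S[r]\to N$ be the additional map. Pass to $N\oplus\mathbb S[r]$, with new inputs $c$ and with new outputs given by the second summand. Take the inclusion of the second summand as the additional map. Applying $\partial^1$ to the new indices gives $(N,c)$, and applying $\partial^0$ gives $(N,0)$. So the section $c=0$ is a homotopy inverse.

In general, write $Y$ as the cofibre of a map $\mathbb S^{\oplus l}\to\mathbb S^{\oplus k}$. Since $N$ is connective, $\operatorname{Map}(\Sigma^{-1}Y,N)$ is naturally the realization of the bar construction
$$[p]\longmapsto(\Omega^\infty N)^{l+pk}.$$
Commuting colimits reduces (b) to the free case.

Now let $\mathcal U_n(s)$ be the space of diagrams
$$\mathbb S[s\sqcup s]\xrightarrow{(a,b)}N_0\rightarrowtail N_1\rightarrowtail\cdots\rightarrowtail N_n$$
in $\mathcal E$. Every map from a free module to an object of $\mathcal E$ has cofibre in $\mathcal E$, so it is a cofibration. Hence $\mathcal U_\bullet(s)$ is the nerve of an ∞-category with an initial object. Putting $\overline{\mathcal U}_n=\operatorname{colim}_{s\in\mathcal Q}\mathcal U_n(s)$, we obtain
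$$\overline{\mathcal U}_0=\overline{\mathcal K},\qquad|\overline{\mathcal U}_\bullet|\simeq J.$$

The quotients $Y_i=N_i/N_0$ are unchanged by the morphisms of $\mathcal Q$. They define a map of simplicial spaces $\overline{\mathcal U}_\bullet\to S_\bullet\mathcal E$. Its fibre over $Y_1\rightarrowtail\cdots\rightarrowtail Y_n$ is $\overline{\mathcal K}{}^{\,Y_n}$. By (b), taking $N_0$ identifies this fibre with $\overline{\mathcal K}$.

Under these identifications all degeneracies, and all faces except $d_0$, act as the identity. Evaluating on split extensions shows that $d_0$ adds $Y_1$, which is an equivalence by (a). The realization lemma now gives a fibre sequence
$$\overline{\mathcal K}\longrightarrow J\longrightarrow|S_\bullet\mathcal E|.$$

The fibre of the first map is therefore $\Omega|S_\bullet\mathcal E|$, which is $K(\mathbb S)$ by (Q2). For $s=\varnothing$, the simplicial space $\mathcal U_\bullet(\varnothing)$ is the simplicial path space of $S_\bullet\mathcal E$. So the induced map from $\mathcal E^{\simeq}$ is the canonical one. ∎

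## 8. Proofs of the main results

*Proof of Theorem A.* Put $\overline{\mathcal T}=\operatorname{colim}_{\mathcal Q}\mathcal T$, and consider the square
$$\begin{array}{ccc}\mathcal T(\varnothing)&\longrightarrow&\overline{\mathcal T}\\ \downarrow&&\downarrow\\ \mathcal E^{\simeq}&\longrightarrow&\overline{\mathcal K}.\end{array}$$
It lies over $J$, with the left column over the empty set. By Theorems 6.1 and 7.1, the fibres of the right column over this point are a point and $K(\mathbb S)$. The point lies in the component of zero, because $C_A$ has Euler characteristic zero. Hence the pullback is $\operatorname{fib}(\chi)$.

We must show that for each $C$ the map
$$F(C)\to R:=\operatorname{fib}_C\big(\overline{\mathcal T}\to\overline{\mathcal K}\big)$$
is acyclic. Pull the diagram $\mathcal T\to\mathcal K$ back along $\{C\}\to\overline{\mathcal K}$. This expresses $R$ as a colimit of spaces $F(\kappa)$ over a weakly contractible ∞-category. By Theorem 5.1 all transition maps are homology isomorphisms. Therefore $F(C)\to R$ is one too.

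The space $R$ is empty or equivalent to $\Omega K(\mathbb S)$, so its fundamental groups are abelian. Its componentwise universal cover therefore pulls back to the maximal abelian covers of the spaces $F(\kappa)$. The second part of Theorem 5.1 shows that $F(C)\to R$ is a homology isomorphism on these covers as well. Hence it is acyclic. With Proposition 3.3 this proves the statements about $\mathfrak M_A$.

By Proposition 3.3, $B\mathfrak W_A$ is a component of $\mathcal T(\{1\},\varnothing)$. By Lemma 2.2 this space maps acyclically to
$$\mathcal T(\varnothing)\times_{\mathcal E^{\simeq}}\mathcal K(\{1\},\varnothing).$$
Acyclic maps are closed under base change and composition, so the last statement follows. ∎

*Proof of Corollary B.* For $A=(2)$ we have $C_A=0$. All nonzero objects of $M(E)$ are isomorphic, with automorphism group $V$. So $\mathfrak M_A=\mathfrak W_A/V$, and $\mathfrak W_A=\operatorname{Aut}(V)$ by spatial realization [Ma].

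Theorem A gives acyclic maps from both classifying spaces to $\Omega_0K(\mathbb S)$. By (Q4) this space has $\pi_1=\mathbb Z/2$ and $\pi_2=\mathbb Z/24\oplus\mathbb Z/2$. Apply the Hurewicz theorem to its universal cover. ∎

*Proof of Corollary C.* Let $\mathcal X$ be the relevant component in Theorem A.

(1) If $\det(1-A)\ne0$, all homotopy groups of $B\operatorname{Aut}(C_A)$ and $B\operatorname{Aut}(C_A,u_A)$ are finite. So $\pi_1\mathcal X$ is finite and all $\pi_i\mathcal X$ are finitely generated. This gives finite generation of the homology.

The universal cover of $\mathcal X$ is rationally $\Omega_0K(\mathbb S)$. By (Q4) its cohomology is polynomial on generators of degrees $4,8,12,\dots$. The fibration with fibre $\Omega K(\mathbb S)$ is principal, so $\pi_1\mathcal X$ acts trivially on the higher rational homotopy groups. Being finite, it also acts trivially on the rational cohomology.

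(2) Here $C_A=\mathbb S/(n-1)$, and $u_A$ is the bottom cell. Every endomorphism under $\mathbb S$ is an equivalence. Their components form a torsor under
$$\pi_1C_A=\mathbb Z/(n-1)\otimes\mathbb Z/2.$$
The corresponding space of automorphisms over $\mathbb Z$ is contractible. So the composite $B\operatorname{Aut}(C_A,u_A)\to K(\mathbb Z)$ is null. By (Q4), $\pi_1\mathcal X$ is the direct product of $K_2(\mathbb Z)=\mathbb Z/2$ and a group of order $\gcd(2,n-1)$. The kernel of $\mathfrak W_A\to\pi_1\mathcal X$ is perfect, which proves the claim.

(3) Let $P$ be the kernel of $\mathfrak M_A\to\pi_1\mathcal X$. It is nontrivial. Otherwise $\mathcal X$ would be aspherical, whereas $\pi_5K(\mathbb S)\otimes\mathbb Q$ injects into $\pi_4\mathcal X\otimes\mathbb Q$.

The Bowen–Franks representation is the action on $\pi_0C_A$. Its kernel therefore contains $P$, with quotient
$$\Gamma=\ker\big(\pi_1\mathcal X\to\operatorname{Aut}(\pi_0C_A)\big).$$

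Suppose $\det(1-A)\ne0$. Then $C_A\otimes\mathbb Z$ has homology in a single degree, so its automorphism space is discrete. Hence $\pi_2B\operatorname{Aut}(C_A)\to K_2(\mathbb Z)$ is zero, and $\Gamma$ contains a central $\mathbb Z/2$. The quotient consists of homotopy classes $1+f$, where $f$ maps the $1$-cells to the $0$-cells by multiples of the Hopf map $\eta$. These classes commute. So $\Gamma$ is nontrivial and solvable, and the Bowen–Franks kernel is neither perfect nor simple.

Suppose $\det(1-A)=0$. Then $C_A$ has a summand $\mathbb S\oplus\Sigma\mathbb S$. The automorphism $1+\eta$ is nontrivial and becomes the identity over $\mathbb Z$. Its class in $\pi_1K(\mathbb S)=K_1(\mathbb Z)$ therefore vanishes, so it lifts to a nontrivial element of $\Gamma$. Again $P$ is a proper nontrivial normal subgroup of the Bowen–Franks kernel. ∎

We do not determine whether the perfect group $P$ is simple or finitely generated.
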